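\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\mass}{\mathfrak{m}}

\begin{document}
\title[Uniqueness for 1D compressible Navier--Stokes]{A monotone-flow approach to uniqueness of finite energy solutions of the one dimensional compressible Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the barotropic compressible Navier--Stokes equations on an interval, with constant viscosity and no-slip boundary conditions, are well posed in the whole energy space. The initial density may be unbounded and may vanish on an arbitrary measurable set. The pressure is any $C^1$ law asymptotic to a power $\rho^\gamma$, $\gamma\geq1$, and need not be monotone. Uniqueness holds among distributional solutions with integrable stress, with no energy inequality or renormalization assumed. The solution depends on the data in a Lipschitz way, in a weak norm, with a constant controlled by the initial energy. We first show that every weak solution is carried by a unique increasing flow. On increasing maps the viscous stress is monotone, while the pressure contributes a Gronwall coefficient which is integrable in time precisely when the initial internal energy is finite. Uniqueness is also obtained for data of infinite energy, with density in $L^q$ for some $q>1$ and momentum in $L^1$.
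\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the uniqueness of weak solutions to the system
\begin{equation}\label{NS}
\left\{
\begin{array}{l}
\rho_t+(\rho u)_x=0,\\[1mm]
(\rho u)_t+(\rho u^2)_x+p(\rho)_x=u_{xx},\\[1mm]
u(t,0)=u(t,1)=0,\qquad (\rho,\rho u)|_{t=0}=(\rho_0,m_0),
\end{array}
\right.
\end{equation}
in $Q=(0,T)\times I$, where $I=(0,1)$ and $T>0$ is arbitrary. The unknowns are the density $\rho\geq0$ and the velocity $u$ of a viscous gas, and $m=\rho u$ is its momentum. On the pressure we assume throughout that
\begin{equation}\label{P}
p\in C^1([0,\infty)),\qquad p(0)=0,\qquad \lim_{r\to\infty}\frac{p'(r)}{r^{\gamma-1}}=1\quad\text{for some }\gamma\geq1 .
\end{equation}
Any positive constant viscosity and any positive value of the limit can be reduced to this case by rescaling time and density. Thus all isentropic laws and the isothermal law are included. The energy of a state is
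\[
E(\rho,m)=\int_I\Big(\frac{m^2}{2\rho}+H(\rho)\Big)dx,\qquad H(r)=r\int_1^r\frac{p(s)}{s^2}\,ds,
\]
with the usual convention that $m=0$ on $\{\rho=0\}$ if $E$ is finite.

Our main goal is to prove that every datum with $E(\rho_0,m_0)<\infty$ generates exactly one weak solution, and that this solution is Lipschitz stable with respect to the datum. No upper bound, lower bound or regularity is imposed on $\rho_0$, and no derivative of the initial velocity is needed. The precise statement is Theorem \ref{main}.

Along the way we describe the density of an arbitrary weak solution. The vacuum set is transported by the flow, and the density is bounded by $Ct^{-1/\gamma}$ for $t>0$. We also show that uniqueness does not stop at the energy space: it holds as soon as $\rho_0\in L^q$ for some $q>1$ and $m_0\in L^1$.

The paper has the following plan. The two subsections below review what was known, fix the notion of solution and explain the method. In Section 2 we construct the flow of a weak solution and estimate the distance between two flows. Section 3 contains the well-posedness theorem and the extension to data of infinite energy.

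\subsection{Motivation: Weak Solutions and Vacuum}

Finite energy weak solutions of the compressible Navier--Stokes equations were constructed by Lions \cite{Lions} and by Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP}, see \cite{Fe} for non-monotone pressures. They are the counterpart of Leray's solutions, and their uniqueness is a basic question of the theory. They coincide with a strong solution when there is one \cite{Germain,FJN}. In two and three dimensions there are also uniqueness theorems at lower regularity, see \cite{Hoff06,DM} and the recent works \cite{PV,HPZ,LQ}.

In one dimension, global well-posedness for regular data without vacuum goes back to Kanel' \cite{Kanel} and Kazhikhov and Shelukhin \cite{KS}. Discontinuous data were treated by Serre \cite{Serre} and Hoff \cite{Hoff87}. Uniqueness and stability of weak solutions in mass coordinates are due to Amosov and Zlotnik \cite{AZ}, see also \cite{Zlotnik}. Other classes of rough data are studied in \cite{LY,CHHN,Danchin}. In this line of work the density is bounded from above and away from zero. Non-uniqueness in much rougher classes than ours is the subject of \cite{Besov}.

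Less is known when vacuum is allowed. Hoff and Smoller \cite{HSm} proved that weak solutions do not create vacuum intervals. Li \cite{Li} used the flow map instead of the mass coordinate to obtain global strong solutions of the heat conducting system with nonnegative density. The result closest to ours is that of Tan, Wang and Zhang \cite{TWZ}. They prove uniqueness for the barotropic system with vacuum when
\[
\rho_0\in L^\infty,\qquad \sqrt{\rho_0}\,u_0\in L^2,\qquad \partial_xu_0\in L^2,
\]
among solutions having the additional regularity which such data produce. To our knowledge, uniqueness for general data of finite energy has remained open, even for $p(\rho)=a\rho^\gamma$.

There are two obstacles. First, the velocity of a weak solution is not known to be Lipschitz, and mass coordinates lose all information on the vacuum set, so a Lagrangian description cannot be taken for granted. Second, if $\rho_0$ is unbounded, then $\|\rho p'(\rho)\|_{L^\infty}$ is of exact order $1/t$ as $t\to0$. This is the coefficient produced by the pressure in the usual stability estimates, and it is not integrable.

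\subsection{Weak Solutions and Monotone Rearrangements}

We work in a class which asks little more than the integrability of each term of \eqref{NS}.

\begin{definition}\label{weak}
Let $\rho_0,m_0\in L^1(I)$ with $\rho_0\geq0$. A pair $(\rho,u)$ with $\rho\geq0$ is a weak solution of \eqref{NS} if:
\begin{enumerate}
\item[i)] $u\in L^1(0,T;W^{1,1}_0(I))$ and $p(\rho)\in L^1(Q)$;
\item[ii)] $\rho$ and $m=\rho u$ have weakly continuous representatives $[0,T]\to L^1(I)$, equal to $\rho_0$ and $m_0$ at $t=0$;
\item[iii)] the continuity equation holds against test functions in $C_c^\infty((0,T)\times[0,1])$, and the momentum equation holds in $\D'(Q)$.
\end{enumerate}
It is a finite energy weak solution if, for some $K$,
\begin{equation}\label{K}
\operatorname*{ess\,sup}_{0<t<T}E(\rho(t),m(t))+\int_Qu_x^2\,dx\,dt\leq K .
\end{equation}
\end{definition}

Observe that $\rho u^2=mu\in L^1(Q)$, since $u\in L^1(0,T;L^\infty)$. By ii) and the Dunford--Pettis theorem, the families $\rho(t)$ and $m(t)$ are equi-integrable. The function $H$ is continuous on $[0,\infty)$ and bounded below. At infinity it is comparable to $r^\gamma$ if $\gamma>1$, and to $r\log r$ if $\gamma=1$. Hence \eqref{K} by itself makes $\rho(t)$ equi-integrable, and also $m(t)$, because
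\begin{equation}\label{equi}
\int_B|m|\,dx\leq\Big(\int_B\rho\,dx\Big)^{1/2}\|\sqrt\rho\,u\|_{L^2}\qquad\text{for }B\subset I .
\end{equation}
Weak continuity then follows from the equations. In particular, solutions in the sense of Lions and Feireisl satisfy Definition \ref{weak}.

We call \emph{characteristic} any absolutely continuous curve $\xi:[0,T]\to[0,1]$ with $\xi'=u(t,\xi)$ a.e. By Carath\'eodory's theorem, at least one characteristic passes through each point of $\overline Q$. Some of them are singled out by the distribution function
\[
M(t,x)=\int_0^x\rho(t,z)\,dz .
\]
It belongs to $C(\overline Q)\cap W^{1,1}(Q)$, it satisfies $M_t=-m$, and the total mass $\mass=M(t,1)$ is constant. The following fact is familiar in one dimensional optimal transport, see \cite{AGS}. We give a proof in our setting.

\begin{lem}\label{quantile}
For a.e. $a\in(0,\mass)$ there is a characteristic $\xi_a$ such that $M(t,\xi_a(t))=a$ for all $t\in[0,T]$.
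\end{lem}

\begin{proof}
The monotone rearrangement $\Xi(t,a)=\min\{x:M(t,x)\geq a\}$ satisfies $M(t,\Xi(t,a))=a$, and it pushes Lebesgue measure on $(0,\mass)$ forward to $\rho(t)$. For $\beta\in C^1([0,\mass])$ we therefore have
\[
\int_I\beta(M)\,dx=\beta(\mass)-\int_0^{\mass}\Xi\,\beta'\,da,\qquad
\frac{d}{dt}\int_I\beta(M)\,dx=-\int_0^{\mass}u(t,\Xi)\,\beta'\,da .
\]
So, for every $t$ and a.e. $a$, the value $\Xi(t,a)$ equals
\[
\xi_a(t):=\Xi(0,a)+\int_0^tu(s,\Xi(s,a))\,ds .
\]
By Fubini's theorem, for a.e. $a$ this equality holds for a.e. $t$. For such $a$ the curve $\xi_a$ is a characteristic, and $M(t,\xi_a(t))=a$ for all $t$ by continuity.
\end{proof}

Let us describe the method. If $X(t,y)$ is the flow of $u$ and $J=X_y$, then \eqref{NS} formally becomes
\begin{equation}\label{formal}
\rho_0X_t-m_0=\psi_y,\qquad \psi=\log J-\int_0^tp(\rho_0/J)\,ds .
\end{equation}
The function $\psi$ is the time integral of the effective viscous flux $u_x-p$. Solving the second equation for $J$ is the classical device of Kazhikhov and Shelukhin \cite{KS}. Without pressure, \eqref{formal} is a forced gradient flow in $L^2(\rho_0\,dy)$ of the functional $-\int\log X_y\,dy$. This functional is convex on increasing maps, for the same reason that the entropy is displacement convex \cite{McCann}, and so two flows with the same data cannot separate.

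The pressure adds a memory term, of size $1/t$ where the gas was initially very dense. Our main observation is that, in the difference of two solutions, this term depends to leading order only on the time integral of the difference of the two functions $\psi$. By the first equation in \eqref{formal}, that integral gains one space derivative and can be estimated in $L^\infty$. Its coefficient then needs to be bounded only in $L^2$, and this is what finite energy provides. The remainder is absorbed by Hardy's inequality.

\section{Properties of the Flow}

We first justify \eqref{formal} for every weak solution, and then compare two solutions. We write $\theta=1/\gamma\in(0,1]$. From \eqref{P} we have $p\geq-C_0$ and $|p'(r)|\leq C(1+r^{\gamma-1})$. Moreover, for each $\eta>0$,
\begin{equation}\label{Peta}
|\gamma p(r)-r^\gamma|+|rp'(r)-r^\gamma|\leq\eta r^\gamma+C_\eta\qquad\text{for all }r\geq0 .
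\end{equation}

\subsection{Characteristics and the volume formula}

Fix a weak solution and define
\begin{equation}\label{Psi}
\Psi(t,x)=\int_0^xm(t,z)\,dz-\int_I(1-z)\,m(t,z)\,dz-\int_0^t\!\!\int_I\big(p(\rho)+mu\big)\,dz\,ds .
\end{equation}
This function is continuous on $\overline Q$, by the weak continuity and equi-integrability of $m$. The momentum equation says that the distribution $\Psi_t-(u_x-p(\rho)-mu)$ does not depend on $x$. Its mean over $I$ vanishes by \eqref{Psi} and the boundary conditions. Thus $\Psi\in W^{1,1}(Q)$ and
\[
\Psi_x=m,\qquad\Psi_t+u\Psi_x=u_x-p(\rho).
\]
It follows that $R=e^{-\Psi}$ is continuous and positive on $\overline Q$, belongs to $W^{1,1}(Q)$, and solves
\begin{equation}\label{Req}
R_t+(Ru)_x=R\,p(\rho)\qquad\text{a.e. in }Q .
\end{equation}
We use $R\,dx$ to measure the distance between characteristics.

\begin{lem}\label{flow}
Exactly one characteristic passes through each point of $\overline Q$. If $X(\cdot,y)$ is the one starting at $y$, then $X(t,\cdot)$ is an increasing homeomorphism of $[0,1]$ and
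\begin{equation}\label{Mconst}
M(t,X(t,y))=M(0,y).
\end{equation}
\end{lem}

\begin{proof}
Let $V(t,x)=\int_0^xR(t,z)\,dz$. By \eqref{Req}, for all $x$ and $s<t$,
\[
V(t,x)-V(s,x)=\int_s^t\Gamma(\tau,x)\,d\tau,\qquad\Gamma=-Ru+\int_0^xR\,p(\rho)\,dz .
\]
Here $\Gamma$ is continuous in $x$ and bounded by an integrable function of time. If $\xi$ is a characteristic, the increment of $V(\tau,\xi(\tau))$ over $[t_k,t_{k+1}]$ equals
\[
\int_{t_k}^{t_{k+1}}\Big(R(t_{k+1},\xi(\tau))\,\xi'(\tau)+\Gamma(\tau,\xi(t_k))\Big)d\tau .
\]
We sum over a partition of $[0,t]$ and let its mesh tend to zero. Dominated convergence gives
\begin{equation}\label{Vchar}
V(t,\xi(t))=V(0,\xi(0))+\int_0^t\!\!\int_0^{\xi(s)}R\,p(\rho)\,dx\,ds .
\end{equation}
For two characteristics, the function $L(t)=\int_{\xi_1(t)}^{\xi_2(t)}R\,dx$ is therefore absolutely continuous, with
\begin{equation}\label{Lprime}
L'(t)=\int_{\xi_1(t)}^{\xi_2(t)}R\,p(\rho)\,dx .
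\end{equation}
As long as $L>0$ we have $L'\geq-C_0L$. Hence $\xi_1(s)<\xi_2(s)$ implies $\xi_1(t)<\xi_2(t)$ for all $t\geq s$.

Next, $M$ is constant along every characteristic $\xi$. Otherwise there would be $s<t$ and a level $a$ as in Lemma \ref{quantile} strictly between $M(s,\xi(s))$ and $M(t,\xi(t))$. The strict order of $\xi$ and $\xi_a$ would then be reversed between the times $s$ and $t$, which we have just excluded.

Now suppose that $\xi_1$ and $\xi_2$ meet. Then $M$ has the same value along both, so at every time $\rho=0$ a.e. between them. Since $p(0)=0$, \eqref{Lprime} gives $L'=0$, and thus $\xi_1=\xi_2$. Consequently $X(t,\cdot)$ is an increasing bijection of $[0,1]$, and so a homeomorphism.
\end{proof}

The map $X$ is continuous on $\overline Q$, and \eqref{Mconst} says that $X(t,\cdot)$ pushes $\rho_0$ forward to $\rho(t)$. We set
\[
\psi(t,y)=\Psi(t,X(t,y))-\Psi(0,y).
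\]
By continuity, there is a bounded nondecreasing function $\omega$ such that
\begin{equation}\label{omega}
|\psi(t,y)|\leq\omega(t),\qquad\omega(0^+)=0 .
\end{equation}

\begin{remark}\label{uniform}
Under \eqref{K}, the function $\omega$ can be chosen to depend only on $p$, $T$ and $K$. Indeed, \eqref{Psi} bounds $\Psi$, and \eqref{equi} gives a modulus of continuity $\omega_0$ for $\Psi(t,\cdot)$. Moreover $\|\Psi(t)-\Psi(0)\|_{L^1}\leq C\sqrt t$ and $|X(t,y)-y|\leq C\sqrt t$. Averaging over an interval of length $\ell\leq1$, we get
\[
|\psi(t,y)|\leq\omega_0(C\sqrt t)+2\omega_0(\ell)+C\sqrt t/\ell ,
\]
and for $t\leq1$ we take $\ell=t^{1/4}$.
\end{remark}

In the rest of this section, $c$ and $C$ are positive constants depending on $p$, $T$ and $\omega$, and $a\asymp b$ means $cb\leq a\leq Cb$. We shall constantly use the functions
\[
\Lambda(t,y)=1+t\rho_0(y)^\gamma,\qquad j=\Lambda^\theta,\qquad\alpha=\frac{\rho_0^\gamma}{\Lambda}.
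\]
Note that $1\leq j\leq C(1+\rho_0)$, that $\alpha\leq1/t$, and that $t^{-\theta}j$ is nonincreasing in $t$.

\begin{proposition}\label{lagr}
For every $t$ the map $X(t,\cdot)$ is absolutely continuous, with derivative $J=e^\psi Y^\theta$. Here, for a.e. $y$, the positive function $Y(\cdot,y)$ solves
\begin{equation}\label{ODE}
Y_t=\gamma F(Y,\psi,\rho_0),\quad Y(0)=1,\qquad F(Y,\psi,r):=Y\,p\big(re^{-\psi}Y^{-\theta}\big).
\end{equation}
Moreover,
\begin{equation}\label{size}
Y\asymp\Lambda,\qquad J\asymp j,\qquad\rho(t,X)\,J=\rho_0 ,
\end{equation}
and for a.e. $t$ the function $\psi(t,\cdot)$ is absolutely continuous, with
\begin{equation}\label{psiy}
\psi_y=\rho_0X_t-m_0 .
\end{equation}
\end{proposition}

\begin{proof}
Choose a finite Borel representative of $\rho$ and write $p(\rho)=\rho\,\pi$, with $\pi=0$ where $\rho=0$. By \eqref{Vchar} and the push-forward property,
\[
V(t,X(t,y))=V(0,y)+\int_0^y\!\!\int_0^t\rho_0(z)\,(R\pi)(s,X(s,z))\,ds\,dz ,
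\]
and the integrand is in $L^1(Q)$ because $p(\rho)$ is. Since $V(t,\cdot)$ is a $C^1$ diffeomorphism onto its image, $X(t,\cdot)$ is absolutely continuous. Differentiating in $y$ and dividing by $R(0,y)$, we find $J=e^\psi Z$ with
\[
Z(t,y)=1+\int_0^te^{-\psi}\rho_0\,\pi(s,X)\,ds .
\]
For a.e. $y$ this function is absolutely continuous in $t$ and nonnegative.

The change of variables formula for increasing absolutely continuous maps, applied to \eqref{Mconst}, gives $\rho(t,X)J=\rho_0$. Hence $Z_t=Z\,p(\rho(t,X))\geq-C_0Z$, so that $Z>0$ and $\rho(t,X)=\rho_0/J$. Then $Y=Z^\gamma$ solves \eqref{ODE}.

With $\varrho=\rho_0/J$ we have $Y\varrho^\gamma=\rho_0^\gamma e^{-\gamma\psi}$. Thus \eqref{Peta} and \eqref{omega} imply
\[
c\rho_0^\gamma-CY\leq Y_t\leq C\rho_0^\gamma+CY ,
\]
and \eqref{size} follows by integration. Finally, the same change of variables shows that $\psi_y=m(t,X)J-m_0$, which is \eqref{psiy}.
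\end{proof}

\subsection{Comparing two Jacobians}

Let $(\bar\rho,\bar u)$ be a second weak solution, with data $(\bar\rho_0,\bar m_0)$. We denote its associated functions by $\bar X,\bar J,\bar Y,\bar\psi$, and we choose one $\omega$ for both solutions. We write $\delta X=X-\bar X$, and similarly for the other quantities. The functions $\Lambda,j,\alpha$ always refer to $\rho_0$. Define
\[
S=\frac{\delta Y}{\gamma\Lambda},\qquad\Theta(t,y)=\int_0^t\delta\psi(s,y)\,ds,\qquad
G=\Big\{y\in I:\ \frac12\leq\frac{1+\bar\rho_0}{1+\rho_0}\leq2\Big\}.
\]
For uniqueness alone, the reader may take $G=I$.

Since $1+tr^\gamma\asymp1+t(1+r)^\gamma$, on $G$ we have $Y\asymp\bar Y\asymp\Lambda$. In particular $S$ is bounded there. From the identity
\[
\delta J=(e^\psi-e^{\bar\psi})Y^\theta+e^{\bar\psi}(Y^\theta-\bar Y^\theta)
\]
and Young's inequality, we obtain
\begin{equation}\label{good}
|\delta J|\leq Cj\,(|\delta\psi|+|S|),\qquad\delta J\,\delta\psi\geq cj\,|\delta\psi|^2-CjS^2\qquad\text{on }G .
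\end{equation}
Outside $G$, the larger of the two initial densities exceeds one plus twice the smaller. Therefore
\begin{equation}\label{bad}
|\delta J|+|\delta J\,\delta\psi|+j|\delta\psi|^2\leq C(1+\rho_0+\bar\rho_0)\leq C\big(\sqrt{\rho_0}-\sqrt{\bar\rho_0}\big)^2\qquad\text{on }I\setminus G .
\end{equation}
The positive term in \eqref{good} comes from the viscosity, and $S$ is the effect of the pressure. The next lemma identifies the leading part of $S$.

\begin{lem}\label{memory}
For every $\eta>0$ there is $C_\eta$ such that, for a.e. $y\in G$ and all $t\in(0,T]$,
\begin{equation}\label{Sest}
|S+\alpha\Theta|\leq\Big(\frac\eta t+C_\eta\Big)\int_0^t\big(|S|+|\delta\psi|\big)\,ds+C\,\frac{|\rho_0-\bar\rho_0|}{1+\rho_0}.
\end{equation}
\end{lem}

\begin{proof}
By \eqref{ODE},
\[
\Lambda S=\int_0^t\big(F(Y,\psi,\rho_0)-F(\bar Y,\bar\psi,\rho_0)\big)ds+\int_0^t\big(F(\bar Y,\bar\psi,\rho_0)-F(\bar Y,\bar\psi,\bar\rho_0)\big)ds .
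\]
In terms of $\varrho=re^{-\psi}Y^{-\theta}$, the derivatives of $F$ are
\[
F_Y=p(\varrho)-\theta\varrho p'(\varrho),\qquad F_\psi=-Y\varrho p'(\varrho),\qquad F_r=Y^{1-\theta}e^{-\psi}p'(\varrho).
\]
Consider, at time $s$ and with $r=\rho_0$, a point of the segment joining $(\bar Y,\bar\psi)$ to $(Y,\psi)$. Its first coordinate is comparable to $\Lambda(s)$ and its second is bounded by $\omega(s)$. Using \eqref{Peta} with a parameter $\eta'$, and the relation $Y\varrho^\gamma=\rho_0^\gamma e^{-\gamma\psi}$, we get at this point
\[
\gamma\Lambda|F_Y|+|F_\psi+\rho_0^\gamma|\leq C\big(\eta'+\omega(s)\big)\rho_0^\gamma+C_{\eta'}\Lambda .
\]
Choose $\eta'$ and $s_\eta>0$ so that $C(\eta'+\omega(s_\eta))\leq\eta$. For $s\geq s_\eta$ we have $\rho_0^\gamma\leq\Lambda(s)/s_\eta$. So, for all $s\leq t$, the right hand side is at most $\eta\rho_0^\gamma+C_\eta\Lambda(t)$.

For the second integral, let $r$ lie between $\rho_0$ and $\bar\rho_0$. Then
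\[
|F_r(\bar Y,\bar\psi,r)|\leq C\big(\bar Y^{1-\theta}+r^{\gamma-1}\big)\leq C(1+\rho_0)^{\gamma-1}.
\]
The mean value theorem now gives
\[
|\Lambda S+\rho_0^\gamma\Theta|\leq(\eta\rho_0^\gamma+C_\eta\Lambda)\int_0^t\big(|S|+|\delta\psi|\big)ds+Ct(1+\rho_0)^{\gamma-1}|\rho_0-\bar\rho_0| .
\]
We divide by $\Lambda$, and use $\alpha\leq1/t$ and $t(1+\rho_0)^\gamma\leq C\Lambda$.
\end{proof}

The integral in \eqref{Sest} will be handled by a weighted form of Hardy's inequality. We write $\A f(s)=\frac1s\int_0^sf$.

\begin{lem}\label{hardy}
Let $b<1$ and $\lambda\geq0$, and let $v>0$ be such that $s^{-b}v(s)$ is nonincreasing on $(0,T)$. For every $t\leq T$, in the norm of $L^2((0,t);v(s)e^{-2\lambda s}ds)$,
\[
\|\A f\|\leq\frac{2}{1-b}\|f\|,\qquad\|s\A f\|\leq\varepsilon(\lambda)\|f\| .
\]
Here $\varepsilon(\lambda)$ depends only on $b,T,\lambda$ and tends to zero as $\lambda\to\infty$.
\end{lem}

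\begin{proof}
For $0<\nu<1$ we have $v(s)\leq\nu^{-b}v(\nu s)$, and hence
\[
\big\|e^{\lambda(1-\nu)s}f(\nu s)\big\|\leq\nu^{-(1+b)/2}\|f\| .
\]
Since $\A f(s)=\int_0^1f(\nu s)\,d\nu$, Minkowski's inequality gives both estimates, with
\[
\varepsilon(\lambda)=\int_0^1\nu^{-(1+b)/2}\sup_{0\leq s\leq T}se^{-\lambda(1-\nu)s}\,d\nu .
\]
This tends to zero by dominated convergence.
\end{proof}

\subsection{The distance between two flows}

We measure the distances between the flows and between the data by
\begin{equation}\label{dist}
\D(t)=\int_I\rho_0\,|\delta X|^2dy,\qquad d=\big\|\sqrt{\rho_0}-\sqrt{\bar\rho_0}\big\|_{L^2}+\|m_0-\bar m_0\|_{L^1}.
\end{equation}
If $\rho_0=\bar\rho_0$, then $\D(t)$ is the squared quadratic Wasserstein distance between $\rho(t)$ and $\bar\rho(t)$, because both flows are increasing. By \eqref{psiy},
\begin{equation}\label{dpsi}
\delta\psi_y=\rho_0\,\delta X_t+f,\qquad f:=(\rho_0-\bar\rho_0)\bar X_t-(m_0-\bar m_0).
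\end{equation}
The function $\D$ is absolutely continuous, since $u,\bar u\in L^1(0,T;L^\infty)$. We multiply \eqref{dpsi} by $\delta X$, which vanishes at $y=0,1$, and integrate by parts. For a.e. $t$ this yields
\begin{equation}\label{identity}
\frac12\D'+\int_I\delta J\,\delta\psi\,dy=-\int_If\,\delta X\,dy .
\end{equation}

\begin{proposition}\label{stab}
Assume that $\int_IH(\rho_0)$ and $\int_IH(\bar\rho_0)$ are at most $K$.
\begin{enumerate}
\item[i)] If $d=0$, the two weak solutions coincide.
\item[ii)] If both solutions satisfy \eqref{K}, then, with $C$ depending only on $p$, $T$ and $K$,
\begin{equation}\label{lagstab}
\sup_{0\leq t\leq T}\D(t)+\int_Qj|\delta\psi|^2\,dy\,dt+\int_0^T\|\delta X\|_{L^\infty}^2\,dt\leq Cd^2 .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
We prove \eqref{lagstab} in both cases, letting the constants depend also on $K$. In case ii), Remark \ref{uniform} removes their dependence on $\omega$. In case i), \eqref{lagstab} gives $X=\bar X$, and therefore $u=\bar u$ and $\rho=\bar\rho$.

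\emph{Step 1: the differential inequality.} In case i) we have $f=0$, and we put $k=0$. In case ii) we put $k(t)=\|\bar u(t)\|_{L^\infty}$, so that $\|k\|_{L^2(0,T)}\leq C$. Note that
\[
|\rho_0-\bar\rho_0|\leq2\sqrt{\bar\rho_0}\,\big|\sqrt{\rho_0}-\sqrt{\bar\rho_0}\big|+\big|\sqrt{\rho_0}-\sqrt{\bar\rho_0}\big|^2,\qquad\int_I\bar\rho_0\bar X_t^2\,dy=\int_I\bar\rho\,\bar u^2\,dx .
\]
So in both cases $d\leq C$ and
\begin{equation}\label{fest}
\|f(t)\|_{L^1}\leq Cd+d^2k(t),\qquad\int_0^t\|f\|_{L^1}\,ds\leq Cd\sqrt t .
\end{equation}
By \eqref{good}, \eqref{bad} and the bound $\int_Ij\,dy\leq C$,
\begin{equation}\label{Xsup}
\|\delta X\|_{L^\infty}\leq\int_I|\delta J|\,dy\leq C\Big(\int_Ij|\delta\psi|^2dy+\int_GjS^2dy\Big)^{1/2}+Cd^2 .
\end{equation}
Since also $|\delta X|\leq1$, the right hand side of \eqref{identity} is at most $Cd\|\delta X\|_{L^\infty}+d^2k$. Using \eqref{good}, \eqref{bad}, \eqref{Xsup} and Young's inequality, we find
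\begin{equation}\label{diff}
\D'+c_1\int_Ij|\delta\psi|^2dy\leq C_1\int_GjS^2dy+C_1d^2(1+k).
\end{equation}
As $S$ is bounded on $G$, this shows in particular that $\D(t)\leq C\sqrt t$.

Let $w(t)=t^{-1/4}e^{-2\lambda t}$, with $\lambda\geq0$ to be chosen, and set
\[
N(t)=\int_0^t\!\!\int_Iwj|\delta\psi|^2\,dy\,ds,\qquad\|h\|_t^2=\int_0^t\!\!\int_Gwj\,h^2\,dy\,ds .
\]
Both $N(t)$ and $\|S\|_t$ are finite. We multiply \eqref{diff} by $w$ and integrate. The weight is decreasing and square integrable, and $w\D\to0$ as $t\to0$. Hence
\begin{equation}\label{weighted}
w(t)\D(t)+c_1N(t)\leq C_1\|S\|_t^2+Cd^2 .
\end{equation}

\emph{Step 2: absorbing the remainder.} For each $y$, the weight $v=s^{-1/4}j$ satisfies the hypothesis of Lemma \ref{hardy} with $b=3/4$. Also,
\[
\int_Gj\,\frac{|\rho_0-\bar\rho_0|^2}{(1+\rho_0)^2}\,dy\leq C\int_G\frac{|\rho_0-\bar\rho_0|^2}{1+\rho_0}\,dy\leq Cd^2 .
\]
Lemmas \ref{memory} and \ref{hardy} thus give
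\[
\|S\|_t\leq\|\alpha\Theta\|_t+\big(8\eta+C_\eta\varepsilon(\lambda)\big)\big(\|S\|_t+N(t)^{1/2}\big)+Cd .
\]
The constants $c_1$ and $C_1$ do not depend on $\eta$ or $\lambda$. Choosing first $\eta$ small and then $\lambda$ large, we obtain
\begin{equation}\label{absorb}
C_1\|S\|_t^2\leq\frac{c_1}{2}N(t)+C\|\alpha\Theta\|_t^2+Cd^2 .
\end{equation}

\emph{Step 3: the leading term.} Integrating \eqref{dpsi} in time, we get $\Theta_y=\rho_0\,\delta X+\int_0^tf\,ds$. By \eqref{fest},
\[
\|\Theta(t)\|_{L^\infty}\leq\int_I|\Theta|\,dy+\int_I|\Theta_y|\,dy\leq\int_0^t\!\!\int_I|\delta\psi|\,dy\,ds+\sqrt{\mass\,\D(t)}+Cd\sqrt t .
\]
Let $\Phi=w\D+N$, which is a bounded function. Since $w$ decreases and $j\geq1$, the last estimate implies $w\|\Theta\|_{L^\infty}^2\leq C(\Phi+d^2)$. Therefore
\begin{equation}\label{lead}
\|\alpha\Theta\|_t^2\leq C\int_0^tg(s)\big(\Phi(s)+d^2\big)ds,\qquad g(s):=\int_Ij\alpha^2\,dy .
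\end{equation}
Here the internal energy enters. For each $y$,
\[
\int_0^Tj\alpha^2\,ds=\rho_0^\gamma\int_1^{1+T\rho_0^\gamma}\tau^{\theta-2}\,d\tau\leq
\begin{cases}
\dfrac{\gamma}{\gamma-1}\,\rho_0^\gamma&\text{if }\gamma>1,\\[3mm]
\rho_0\log(1+T\rho_0)&\text{if }\gamma=1 .
\end{cases}
\]
In both cases this is at most $C(1+|H(\rho_0)|)$, and so $\|g\|_{L^1(0,T)}\leq C$.

Combining \eqref{weighted}, \eqref{absorb} and \eqref{lead}, we arrive at
\[
\Phi(t)\leq Cd^2+C\int_0^tg\,\Phi\,ds .
\]
Gronwall's lemma gives $\Phi\leq Cd^2$, and then $\|S\|_T^2\leq Cd^2$ by \eqref{absorb} and \eqref{lead}. Since $w\geq w(T)>0$, these bounds and \eqref{Xsup} prove \eqref{lagstab}.
\end{proof}

\section{Well-posedness, stability and data of infinite energy}

\subsection{The energy space}

For power laws, the existence of finite energy solutions belongs to the classical theory. We include a short construction which covers all the pressures in \eqref{P}. It consists in restricting the flow to piecewise affine increasing maps.

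\begin{proposition}\label{exist}
If $E(\rho_0,m_0)<\infty$, there is a weak solution such that, for a.e. $t$,
\begin{equation}\label{EI}
E(\rho(t),m(t))+\int_0^t\!\!\int_Iu_x^2\,dx\,ds\leq E(\rho_0,m_0).
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: the scheme.} Write $m_0=\sqrt{\rho_0}\,\zeta_0$, where $\zeta_0\in L^2(I)$ vanishes on $\{\rho_0=0\}$. Divide $I$ into $n$ equal cells, and let $\rho_0^n$ be the cell average of $\rho_0$ plus $1/n$. Then $\rho_0^n\to\rho_0$ a.e. and in $L^1$. By Jensen's inequality for $r^\gamma$ or $r\log(1+r)$, the functions $H(\rho_0^n)$ are equi-integrable, so they converge to $H(\rho_0)$ in $L^1$.

Let $\mathcal V_n$ be the space of continuous functions which are affine on each cell and vanish at $0$ and $1$. We look for $X^n(t)\in y+\mathcal V_n$ with $X^n(0)=y$, and we set
\[
U^n=X^n_t,\qquad J^n=X^n_y,\qquad\sigma^n=\frac{U^n_y}{J^n}-p\Big(\frac{\rho_0^n}{J^n}\Big).
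\]
We require that, for all $\varphi\in\mathcal V_n$,
\[
\int_I\big(\rho_0^nU^n_t\varphi+\sigma^n\varphi_y\big)dy=0,\qquad\int_I\rho_0^nU^n(0)\,\varphi\,dy=\int_I\sqrt{\rho_0^n}\,\zeta_0\,\varphi\,dy .
\]
This is a system of ordinary differential equations, locally Lipschitz in the region $J^n>0$. Taking $\varphi=U^n$ and using $rH'-H=p$, we get
\begin{equation}\label{En}
\int_I\Big(\frac{\rho_0^n}{2}|U^n|^2+J^nH\Big(\frac{\rho_0^n}{J^n}\Big)\Big)dy+\int_0^t\!\!\int_I\frac{|U^n_y|^2}{J^n}\,dy\,ds\leq\int_I\Big(\frac{\zeta_0^2}{2}+H(\rho_0^n)\Big)dy .
\end{equation}
Since $\int_IJ^n\,dy=1$, this bounds $U^n_y$ in $L^2_tL^1_y$ and $J^np(\rho_0^n/J^n)$ in $L^\infty_tL^1_y$.

\emph{Step 2: compactness.} Put $\psi^n=\int_0^t\sigma^n\,ds$ and $q^n=\rho_0^nU^n-\sqrt{\rho_0^n}\,\zeta_0$. Then
\begin{equation}\label{psin}
\int_I\psi^n\varphi_y\,dy=-\int_Iq^n\varphi\,dy\qquad\text{for }\varphi\in\mathcal V_n .
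\end{equation}
The functions $q^n(t)$ are equi-integrable, as in \eqref{equi}. Testing with hat functions, we control the jumps of the piecewise constant function $\psi^n$ and find
\[
|\psi^n(t,y)-\psi^n(t,y')|\leq\omega_0(|y-y'|+2/n),
\]
with a modulus $\omega_0$ independent of $n$ and $t$. Moreover, by \eqref{psin},
\[
\frac{d}{dt}\int_IJ^n\psi^n\,dy=-\int_Iq^nU^n\,dy-\int_IJ^np(\rho_0^n/J^n)\,dy ,
\]
which is bounded in $L^2_t$. Hence $\psi^n$ is uniformly bounded.

By the definition of $\sigma^n$, the function $Y^n=(e^{-\psi^n}J^n)^\gamma$ solves \eqref{ODE} with $\psi^n$ and $\rho_0^n$. As in Proposition \ref{lagr}, it follows that $c\leq J^n\leq C(1+\rho_0^n)$. In particular $X^n$ exists on all of $[0,T]$. The lower bound on $J^n$ also gives $\|\psi^n(t)-\psi^n(s)\|_{L^1}\leq C|t-s|^{1/2}$. Averaging as in Remark \ref{uniform} and using the Arzel\`a--Ascoli argument, we extract a subsequence with $\psi^n\to\psi$ uniformly, where $\psi$ is continuous and $\psi(0)=0$.

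By continuous dependence in \eqref{ODE}, $J^n$ converges for a.e. $y$, uniformly in $t$. It therefore converges in $C([0,T];L^1)$, to some $J\geq c$, and $X^n\to X$ uniformly. Along a further subsequence, $U^n_y/\sqrt{J^n}$ converges weakly in $L^2(Q)$. Since $\sqrt{J^n}\to\sqrt J$ in $L^2(Q)$, the limit is $U_y/\sqrt J$, where $U=X_t\in L^2(0,T;W^{1,1}_0)$. Also $\sqrt{\rho_0^n}\,U^n\to\sqrt{\rho_0}\,U$ weakly-$*$ in $L^\infty_tL^2_y$. Passing to the limit in \eqref{psin} and \eqref{ODE}, we obtain \eqref{formal}. In particular,
\[
\psi_y=\rho_0U-m_0,\qquad J\psi_t=U_y-Jp(\rho_0/J).
\]

\emph{Step 3: Eulerian variables.} The map $X(t,\cdot)$ is an absolutely continuous homeomorphism with Lipschitz inverse. Define $\rho(t,X)=\rho_0/J$ and $u(t,X)=U$. Lower semicontinuity in \eqref{En} gives \eqref{EI}.

For a test function $\varphi(t,x)$, let $\chi=\varphi(t,X)$. The continuity equation is the identity $\int_Q\rho_0\chi_t=0$. Let now $\varphi\in C_c^\infty(Q)$. Then $\chi_y=\varphi_x(t,X)J$ and $\chi_{ty}\in L^1(Q)$. Since $\psi$ is bounded, we may integrate by parts in $y$ and then in $t$:
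\[
\int_Q\rho_0U\chi_t=\int_Q\psi_y\chi_t=-\int_Q\psi\,\chi_{ty}=\int_Q\psi_t\chi_y .
\]
After the change of variables $x=X(t,y)$, this is the momentum equation. Finally, as $t\to0$ we have $X\to y$ and $\psi\to0$ uniformly. So $\rho(t)\rightharpoonup\rho_0$, and for $\varphi\in C_c^\infty(I)$,
\[
\int_Im(t)\varphi\,dx=\int_I\big(m_0\,\varphi(X)-\psi J\varphi'(X)\big)dy\longrightarrow\int_Im_0\varphi\,dy .
\]
Weak continuity in time follows from \eqref{EI}, as explained after Definition \ref{weak}.
\end{proof}

We can now state the main result. For $h\in L^1(I)$ we use the norm
\[
\|h\|_*=\sup\Big\{\int_Ih\varphi\,dx:\ \varphi\in C^1([0,1]),\ \varphi(0)=\varphi(1)=0,\ |\varphi'|\leq1\Big\}.
\]

\begin{thm}\label{main}
Let $p$ satisfy \eqref{P}, let $T>0$, and let $E(\rho_0,m_0)\leq E_0<\infty$. Below, $C$ depends only on $p$, $T$ and $E_0$.
\begin{enumerate}
\item \textbf{(Existence and uniqueness)} Problem \eqref{NS} has exactly one weak solution in the sense of Definition \ref{weak}. It has finite energy and satisfies \eqref{EI}.

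\item \textbf{(Flow and vacuum)} The velocity has a unique flow $X$. Each $X(t,\cdot)$ is an absolutely continuous homeomorphism with Lipschitz inverse, and
\[
\frac{C^{-1}\rho_0(y)}{(1+t\rho_0(y)^\gamma)^{1/\gamma}}\leq\rho(t,X(t,y))\leq\frac{C\rho_0(y)}{(1+t\rho_0(y)^\gamma)^{1/\gamma}}\qquad\text{for a.e. }y .
\]
In particular $\rho(t)\leq Ct^{-1/\gamma}$, and $\{\rho(t)=0\}=X(t,\{\rho_0=0\})$ up to a null set.

\item \textbf{(Lipschitz stability)} If $(\bar\rho,\bar u)$ is the solution with data $(\bar\rho_0,\bar m_0)$ of energy at most $E_0$, then
\begin{multline*}
\sup_{0\leq t\leq T}\|\rho-\bar\rho\|_*+\Big(\int_0^T\big(\|m-\bar m\|_*^2+\|X-\bar X\|_{L^\infty}^2\big)dt\Big)^{1/2}\\
\leq C\Big(\big\|\sqrt{\rho_0}-\sqrt{\bar\rho_0}\big\|_{L^2}+\|m_0-\bar m_0\|_{L^1}\Big).
\end{multline*}
\end{enumerate}
\end{thm}

\begin{proof}
The first assertion follows from Propositions \ref{exist} and \ref{stab} i). By \eqref{EI}, the solution satisfies \eqref{K} with $K$ depending only on $p$ and $E_0$. The second assertion is then contained in Lemma \ref{flow}, Remark \ref{uniform} and Proposition \ref{lagr}.

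For the third, let $\varphi$ be as in the definition of $\|\cdot\|_*$. Since $\|\rho_0-\bar\rho_0\|_{L^1}\leq Cd$,
\[
\int_I(\rho-\bar\rho)\varphi\,dx=\int_I\rho_0\big(\varphi(X)-\varphi(\bar X)\big)dy+\int_I(\rho_0-\bar\rho_0)\varphi(\bar X)\,dy\leq\sqrt{\mass\,\D}+Cd .
\]
Similarly, by \eqref{psiy} and an integration by parts,
\begin{align*}
\int_I(m-\bar m)\varphi\,dx&=\int_I(\delta\psi_y+m_0-\bar m_0)\,\varphi(X)\,dy+\int_I\bar\rho_0\bar X_t\big(\varphi(X)-\varphi(\bar X)\big)dy\\
&\leq C\Big(\int_Ij|\delta\psi|^2dy\Big)^{1/2}+d+C\|\delta X\|_{L^\infty}.
\end{align*}
We conclude by \eqref{lagstab}.
\end{proof}

\begin{remark}
Hoff and Serre \cite{HSe} found a failure of uniqueness and continuous dependence for two masses of gas separated by a vacuum. This does not conflict with Theorem \ref{main}. One of their two solutions lets the masses move independently, with no stress across the gap. In Definition \ref{weak}, as in the Lions--Feireisl theory, the velocity is a Sobolev function on all of $I$ and the viscous term acts also where $\rho=0$. The theorem then determines $u$ on the vacuum set as well.
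\end{remark}

\subsection{Data of infinite energy}

If $H(\rho_0)$ is not integrable, neither is the coefficient $g$ in \eqref{lead}. Uniqueness can still be proved, by an argument in the spirit of Nagumo's criterion for ordinary differential equations. It uses the exact constant in Lemma \ref{hardy}.

\begin{thm}\label{rough}
\textbf{(Uniqueness beyond the energy space)} Let $p$ satisfy \eqref{P}, let $0\leq\rho_0\in L^q(I)$ for some $q>1$, and let $m_0\in L^1(I)$. Then \eqref{NS} has at most one weak solution.
\end{thm}

\begin{proof}
We may assume $q<\infty$. Take two solutions and use the notation of Section 2. Now $G=I$ and $f=0$, and the last term of \eqref{Sest} vanishes. Thus, for each $\eta>0$ and all sufficiently small times,
\begin{equation}\label{Ssmall}
|S|\leq\alpha|\Theta|+2\eta\,\A\big(|S|+|\delta\psi|\big).
\end{equation}

\emph{Step 1: the order of vanishing.} Put
\[
n_1(t)=\int_0^t\!\!\int_Ij|\delta\psi|^2\,dy\,ds,\qquad n_2(t)=\int_0^t\!\!\int_IjS^2\,dy\,ds .
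\]
By \eqref{identity} and \eqref{good}, we have $\D+n_1\leq Cn_2$. Let $\eta$ and $t$ be small.

If $t\rho_0(y)^\gamma\leq\eta$, then $1\leq j\leq2$ and $\alpha\leq\eta/s$ for $s\leq t$. Hence $|S|\leq3\eta\A(|S|+|\delta\psi|)$ on $(0,t)$, and Lemma \ref{hardy} with $v=1$ and $b=\lambda=0$ gives
\[
\int_0^tjS^2\,ds\leq C\eta^2\int_0^tj|\delta\psi|^2\,ds .
\]
If $t\rho_0(y)^\gamma>\eta$, we use that $S$ is bounded and that $j(s,y)\leq C_\eta(t^\theta\rho_0)^q$ for $s\leq t$. Together, the two cases give
\[
n_2(t)\leq C\eta^2n_1(t)+C_\eta t^{1+q\theta}\|\rho_0\|_{L^q}^q .
\]
Fixing $\eta$ small, we conclude that
\begin{equation}\label{order}
\D(t)+n_1(t)+n_2(t)=O(t^{1+q\theta})\qquad\text{as }t\to0 .
\end{equation}

\emph{Step 2: a contraction.} Choose $a$ with $1+\theta<a<1+q\theta$. Let $\|\cdot\|$ be the norm of $L^2((0,t_0)\times I;\,t^{-a}j\,dy\,dt)$, with $t_0$ to be fixed. By \eqref{order}, $\|\delta\psi\|$ and $\|S\|$ are finite. By Lemma \ref{hardy} with $b=\theta-a$, the norm of $\A$ in this space is at most
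\[
\kappa=\frac{2}{1-\theta+a}<1 .
\]
From \eqref{ODE}, \eqref{Peta} and \eqref{omega} we have, for every $\eta'>0$,
\[
|Y_t-\rho_0^\gamma|\leq C\big(\eta'+\omega(t)\big)\rho_0^\gamma+C_{\eta'}\Lambda .
\]
So $Y/\Lambda\to1$ as $t\to0$, uniformly in $y$, and the same holds for $\bar Y$. Take a new $\eta\in(0,1)$. Applying the mean value theorem to $e^\psi Y^\theta$, we can choose $t_0$ so small that \eqref{Ssmall} holds on $(0,t_0)$ and
\[
\delta J\,\delta\psi\geq j\big((1-\eta)|\delta\psi|^2-(1+\eta)|S|\,|\delta\psi|\big)\qquad\text{for }t\leq t_0 .
\]
On the other hand, \eqref{identity} and \eqref{order} imply
\[
\int_0^{t_0}\!\!\int_It^{-a}\,\delta J\,\delta\psi\,dy\,dt=-\frac12t_0^{-a}\D(t_0)-\frac a2\int_0^{t_0}t^{-a-1}\D\,dt\leq0 .
\]
Since $\alpha|\Theta|\leq\A|\delta\psi|$, we have obtained the two inequalities
\[
(1-\eta)\|\delta\psi\|\leq(1+\eta)\|S\|,\qquad\|S\|\leq\kappa\|\delta\psi\|+2\eta\kappa\big(\|S\|+\|\delta\psi\|\big).
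\]
For $\eta$ small in terms of $1-\kappa$, they force $\delta\psi=S=0$. Hence $X=\bar X$ on $[0,t_0]$, and the solutions agree there. Their common density at time $t_0$ is bounded, by \eqref{size}. Proposition \ref{stab} i), applied from the time $t_0$, finishes the proof.
\end{proof}

\begin{remark}
For a power law, the differential equations in \eqref{NS} are invariant under
\[
(\rho,u)(t,x)\mapsto\big(\lambda^2\rho,\ \lambda^{\gamma-1}u\big)\big(\lambda^{2\gamma}t,\ \lambda^{\gamma+1}x\big).
\]
This scaling preserves the norm of $(\rho_0,m_0)$ in $L^{(\gamma+1)/2}\times L^1$. For $\gamma>1$, Theorem \ref{rough} therefore gives uniqueness for arbitrarily large data in this critical space. We do not claim that a weak solution exists for every such datum: Proposition \ref{exist} requires finite energy.
\end{remark}

\end{document}
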